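\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathbb{R}\mathrm{Hom}}
\newcommand{\sHom}{\mathbb{R}\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Proj}{\mathrm{Proj}\,}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{A Lefschetz hyperplane theorem for saturated dg-categories}
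\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a saturated dg-category is geometric, away from finitely many points, as soon as one of its hyperplane sections is. Let $T$ admit a spherical functor to the derived category of a smooth projective non-uniruled variety $H$, with twist $N^{-1}[2]$ for an ample line bundle $N$. Then $H$ is an ample divisor in a projective variety $X$, and $T$ localizes onto a twisted derived category of the complement of a finite subset of $X$. No t-structure is assumed. We deduce a characterization of twisted derived categories of smooth projective varieties, and birational commutativity theorems for Calabi--Yau and Fano categories. We also show that a bounded system of points in the sense of To\"en and Vaqui\'e is enough to make $T$ geometric in dimension one, and is not enough in dimension two.
\end{abstract}

\maketitle

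\tableofcontents

\section*{Introduction}

Saturated dg-categories arise from representation theory, from symplectic topology and from semi-orthogonal decompositions, usually with no variety in sight. A basic problem is to recognize those which are derived categories of varieties.

To\"en and Vaqui\'e gave an answer in \cite[Thm. 7.2]{tv2}. They start from a bounded set $\cP$ of objects of $T$ which behave like the skyscraper sheaves of a variety, and they require $\cP$ to cogenerate a t-structure which is noetherian and open in families. They then construct a moduli space for $\cP$, and identify $T$ with a twisted derived category of this space provided that it is proper. As they point out, the conditions on the t-structure and the properness are hard to verify from $T$ alone. Moreover, all the points of the variety must be known in advance.

The main result of this paper is Theorem \ref{main}, which needs none of these data. Its input is a single dg-functor
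$$i^*: T\longrightarrow \Perf(H),$$
where $H$ is a smooth projective variety of dimension $d-1$. Writing $i_*$ for the right adjoint, the conditions are the following.
\begin{enumerate}
\item The dg-category $T$ is saturated.
\item The fibre of the unit $\id\to i_*i^*$ is an autoequivalence of $T$.
\item The cone of the counit $i^*i_*\to\id$ is the tensor product by $N^{-1}[2]$, with $N$ an ample line bundle.
\item The variety $H$ is not uniruled.
\end{enumerate}
We construct a normal projective variety $X$ of dimension $d$ containing $H$ as an ample divisor with normal bundle $N$, a finite set $\Sigma\subset X\setminus H$ outside which $X$ is smooth, a Brauer class $\alpha$ on $X\setminus\Sigma$, and a Morita equivalence
$$T/\cK\simeq\Perf(X\setminus\Sigma,\alpha)$$
which turns $i^*$ into the restriction to $H$. The subcategory $\cK$ is generated by one object, and it has finite support over a commutative ring which acts on $T$.

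Conditions (2) and (3) say that $i^*$ is a spherical functor with the formal properties of the restriction to a hyperplane section. They do not say that $T$ is commutative, even to first order along $H$. This is a consequence of (4), which may be replaced by a weaker vanishing condition, or by the hypothesis that the points of $H$ are point objects of $T$. Some condition of this kind is needed, and so is the set $\Sigma$ (see \S\ref{examples}).

The theorem has three groups of consequences. First, it gives a reconstruction theorem without t-structure. A saturated dg-category with a system of points is the twisted derived category of a smooth projective variety, with its skyscrapers, if and only if the system contains an ample divisor (Theorem \ref{recon}). Boundedness, openness and properness are all part of the conclusion.

Second, it settles the recognition problem in dimension one, where a divisor is a point. A single $1$-spherical object makes a saturated dg-category birational to a curve, and a bounded system of points of dimension one makes it the derived category of a smooth projective curve (Corollary \ref{curves}). The latter statement is false in dimension two (Proposition \ref{counter}).

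Third, it applies to Calabi--Yau and Fano categories. For a $d$-Calabi--Yau category and $H$ canonically polarized, conditions (3) and (4) are automatic: any non-zero spherical functor $T\to\Perf(H)$ makes $T$ birational to a variety with trivial canonical class (Theorem \ref{cy}). A non-commutative Fano variety with a commutative, non-split anticanonical divisor is birational to a Gorenstein canonical Fano variety containing that divisor (Theorem \ref{fano}). In particular a non-split factorization of $N^{-1}[2]$ into spherical twists on a Calabi--Yau variety $H$ produces a Fano variety containing $H$ (Corollary \ref{twists}). This is the algebraic form of the construction of a mirror from a Fukaya--Seidel category, once a mirror of the fibre is known. An application of this type was hoped for in \cite{tv2}.

The proof has three steps. We map $H$ to the moduli space of simple objects of $T$ constructed in \cite{tv1}, and we show that this space is smooth along $H$: the obstructions are bivector fields vanishing on $H$. Next we consider the graded ring $Z=\bigoplus_n\Hom(\id,L^n)$, where $L^{-1}$ is the autoequivalence in (2). A polar part along $H$ on the moduli space comes from $Z$ unless it is obstructed in $HH^1(T)$. This group is finite dimensional and does not depend on the order of the pole, so $Z$ is large. Finally we show that a neighbourhood of $H$ in the moduli space is open in $\Proj Z$. Its complement misses an ample divisor and is therefore finite.

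Several of these ideas have precedents. The view of $i^*$ as a non-commutative divisor is due to Seidel \cite{se}. Lifting properties from $A/(s)$ to a graded algebra $A$ is the method of \cite{atv}. The closest result we know is in dimension one: following a construction of van Roosmalen \cite{vr}, Polishchuk \cite{po} uses the powers of a spherical twist to describe the category generated by a suitable pair of $1$-spherical objects by an order over a curve. Our count of sections adapts the classical one for divisors with ample normal bundle \cite[Ch. III]{ha}, and we use Koszul objects as in \cite{bik}. The passage from a Fano threefold to a product of spherical twists on a K3 surface, which is the direction opposite to ours, is studied in \cite{nv}.

Our results have two limitations. Theorem \ref{recon} concerns projective varieties, whereas \cite{tv2} also covers non-projective algebraic spaces. And in the Calabi--Yau and Fano cases we do not describe the subcategory $\cK$.

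\medskip
\noindent\textbf{Conventions:} The field $k$ is algebraically closed of characteristic zero. All functors are derived. Dg-functors, their morphisms and their cones are taken in derived categories of bimodules \cite{to1}. Points are closed unless we say otherwise.

\section{Families of simple objects}

We fix a non-zero saturated (that is smooth, proper and triangulated) dg-category $T$ and a generator $G$ of $T$. We write $T(E,F)$ for the complexes of morphisms, $\Hom^j(E,F)$ for their cohomology, $S_T$ for the Serre functor, and $\widehat T$ for the dg-category of modules. A dg-functor between saturated dg-categories has both adjoints.

Let $Y$ be a quasi-separated algebraic space of finite type with a $\mathbb G_m$-gerbe $\alpha$. We denote by $D(Y,\alpha)\supset\Perf(Y,\alpha)$ the dg-categories of twisted quasi-coherent and perfect complexes. The second one is saturated if $Y$ is smooth and projective \cite[Cor. 5.4]{to2}. A \emph{family} of objects of $T$ is a dg-functor $\phi:T\to\Perf(Y,\alpha)$. This is the notion of \cite{tv1}, composed with the duality of perfect complexes. A family extends to an adjoint pair of continuous dg-functors
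$$\phi:\widehat T\rightleftarrows D(Y,\alpha):\Phi .$$
Its member at $y\in Y$ is $x_y:=\Phi(k(y))\in T$, so that $T(E,x_y)$ is dual to the fibre of $\phi E$ at $y$.

The endomorphisms of the family form an untwisted perfect complex $\cA_Y$, with fibres $T(x_y,x_y)$, and $\RHom(\phi,P\otimes\phi)=\mathbb R\Gamma(Y,P\otimes\cA_Y)$ for $P$ quasi-coherent. For $u:V\to Y$ \'etale with $V$ affine, adjunction gives
\begin{equation}\label{local}
\mathbb R\Gamma(V,\cA_Y)=\RHom(u^*\phi,u^*\phi)=\RHom(u^*\phi\Phi,u^*).
\end{equation}
If $Y$ is a smooth separated scheme with tangent sheaf $\cT_Y$, then $\Hom^p(u^*,u^*)=\Gamma(V,\Lambda^p\cT_Y)$ by the Hochschild--Kostant--Rosenberg theorem.

An object $x$ is \emph{simple} if $\Hom^0(x,x)=k$ and $\Hom^{j}(x,x)=0$ for $j<0$. If all the $x_y$ are simple, the cone of $\OO_Y\to\cA_Y$ has Tor-amplitude in degrees $\geq1$. For a coherent sheaf $P$ we then have
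\begin{equation}\label{scalar}
\Hom^0(\phi,P\otimes\phi)=H^0(Y,P),\qquad \Hom^{j}(\phi,P\otimes\phi)=0\quad(j<0).
\end{equation}
In this case $\phi G$ has full support. Hence $\sHom(\phi G,P)$ vanishes on an open subset only if $P\in D(Y,\alpha)$ does.

By \cite{tv1} (see also \cite[\S2]{tv2}), the stack of simple objects is a $\mathbb G_m$-gerbe over an algebraic space $M_T$ locally of finite type, and its derived enhancement has tangent complex $\cA[1]$. In particular, given a square-zero extension of an affine scheme $V$ with ideal $P$, the obstruction to extending a family lies in $H^2(V,P\otimes\cA_V)$ and is functorial in the extension.

\begin{lem}\label{diag}
The diagonal of $M_T$ is an immersion. If $(y,y')$ lies in its closure, then $\Hom^0(x_y,x_{y'})$ and $\Hom^0(x_{y'},x_y)$ are non-zero.
\end{lem}

\pf The second assertion is semi-continuity. For the first, work in an \'etale neighbourhood of $(y,y)$. There the complex of morphisms between the two universal families is represented by a complex of free modules $\OO\xrightarrow{\partial}\OO^a\to\cdots$ starting in degree $0$, with $\partial$ vanishing at $(y,y)$. On the closed subscheme $\{\partial=0\}$ the section $1$ is a morphism between the two families. It is an isomorphism at $(y,y)$, hence everywhere after shrinking. Conversely, an isomorphism between the two families over a test scheme is a unit killed by $\partial$. So the diagonal is locally $\{\partial=0\}$. \epf

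We recall \cite[Def. 5.1, 5.2, 5.6]{tv2}.

\begin{df}
A \emph{point object of dimension $d$} is an object $x$ such that $S_Tx\simeq x[d]$ and the dg-algebra $T(x,x)$ is quasi-isomorphic to an exterior algebra on $d$ generators of degree $1$. A \emph{system of points of dimension $d$} is a set $\cP$ of pairwise orthogonal point objects of dimension $d$, such that every $E\neq0$ has $T(E,x)\neq0$ for some $x\in\cP$. It is \emph{bounded} if it lies in an open subspace of finite type of $M_T$.
\end{df}

\begin{lem}\label{point}
If $x_y$ is a point object of dimension $d$, then $M_T$ is smooth of dimension $d$ at $y$, and $\Phi:\RHom(k(y),k(y))\to T(x_y,x_y)$ is a quasi-isomorphism.
\end{lem}

\pf The dg-Lie algebra $T(x_y,x_y)$ is quasi-isomorphic to an abelian one, which gives smoothness, as in the proof of \cite[Thm. 6.1]{tv2}. In cohomology $\Phi$ is a morphism of exterior algebras. In degree $1$ it is the identification of the tangent space of $M_T$ with $\Hom^1(x_y,x_y)$. \epf

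We will also use that a simple perfect complex with finite support on a smooth space is a shift of a skyscraper sheaf \cite[Lem. 4.5]{hu}.

\section{Divisors in a saturated dg-category}

A dg-functor $i^*$ with right adjoint $i_*$ is \emph{spherical} if the fibre of $\id\to i_*i^*$ and the cone $C$ of $i^*i_*\to\id$ are autoequivalences. By the main theorem of \cite{al}, the left adjoint $i_!$ of $i^*$ then satisfies $i_*\simeq i_!C[-1]$. The right adjoint of $i_*$ is therefore
\begin{equation}\label{shriek}
i^!\simeq C^{-1}i^*[1].
\end{equation}

\begin{df}\label{divisor}
Let $d\geq1$. A \emph{divisor} of $T$ consists of a non-empty smooth projective scheme $H$ of pure dimension $d-1$, a $\mathbb G_m$-gerbe $\beta$ on $H$, and a spherical dg-functor $i^*:T\to\Perf(H,\beta)$ such that $C$ is the tensor product by $N^{-1}[2]$ for a line bundle $N$. We call $N$ the \emph{normal bundle}.
\end{df}

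We denote by $L$ the inverse of the fibre of $\id\to i_*i^*$. There are two triangles of dg-functors
\begin{equation}\label{triangles}
N^{-1}[1]\longrightarrow i^*i_*\longrightarrow\id\xrightarrow{\ \theta\ }N^{-1}[2],
\qquad\quad
\id\xrightarrow{\ s\ }L\longrightarrow i_*i^*L .
\end{equation}
Note that $i^!\simeq N\otimes i^*[-1]$, and that $i^*E=0$ implies $LE\simeq E$. We view $i^*$ as a family, with members $x_h=i_*k(h)$.

\medskip
\noindent\textbf{Examples.} The restriction to a smooth divisor $H$ of a smooth projective variety is a divisor, with $L=\OO(H)\otimes-$. For $d=1$, a divisor is a finite set of pairwise orthogonal point objects of dimension $1$. These are the $1$-spherical objects of \cite{st}, and $L$ is the product of their twists.

\begin{lem}\label{ext}
\begin{enumerate}
\item The objects $x_h$ are simple and pairwise orthogonal, and $S_Tx_h\simeq x_h[d]$.
\item Suppose that $H^0(H,\Lambda^2\cT_H\otimes N^{-1})=0$, or that all the $x_h$ are point objects. Then there are exact sequences
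$$0\to\Lambda^p\cT_H\to\cH^p(\cA_H)\to\Lambda^{p-1}\cT_H\otimes N\to0,$$
and the algebra $\Hom^*(x_h,x_h)$ has dimension $2^d$ and is generated in degree $1$.
\end{enumerate}
\end{lem}

\pf (1) Put $B=\RHom(k(h),k(h'))$. As $T(x_h,x_{h'})=\RHom(i^*i_*k(h),k(h'))$, the first triangle in \eqref{triangles} gives a triangle
$$B\longrightarrow T(x_h,x_{h'})\longrightarrow B[-1].$$
This proves simplicity and orthogonality. By Serre duality on $H$ we have, functorially in $E$,
$$T(x_h,E)\simeq\RHom(k(h),i^*E[-1])\simeq\RHom(i^*E,k(h)[d])^\vee\simeq T(E,x_h[d])^\vee .$$

(2) By \eqref{local} the same triangle gives a long exact sequence
$$\cdots\to\Lambda^p\cT_H\to\cH^p(\cA_H)\to\Lambda^{p-1}\cT_H\otimes N\to\Lambda^{p+1}\cT_H\to\cdots$$
whose connecting map is the product with the section $\theta_0$ of $\Lambda^2\cT_H\otimes N^{-1}$ defined by $\theta$. Likewise, for $h=h'$ the connecting map of the triangle in (1) is the product with $\theta_0(h)$. If $x_h$ is a point object then $\Hom^1(x_h,x_h)$ has dimension $d$, which forces $\theta_0(h)=0$. So $\theta_0=0$ under either hypothesis. We get the exact sequences, and $\Hom^*(x_h,x_h)$ is a free module over the exterior algebra $H^*(B)$ on the identity and one element of degree $1$. \epf

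\section{The neighbourhood of a divisor}

We fix a divisor of $T$. It is classified by a morphism $\iota:H\to M_T$. For an open subspace $M\subset M_T$ of finite type containing $\iota(H)$, we write $\phi:T\to\Perf(M,\alpha)$ for the universal family. Thus $\iota^*\alpha\simeq\beta$, $\iota^*\phi\simeq i^*$ and $\Phi\iota_*\simeq i_*$. The space $M$ need not be separated.

\begin{lem}\label{closed}
Under the hypothesis of Lemma \ref{ext}(2), we can choose $M$ so that $\iota:H\to M$ is a closed immersion with conormal sheaf $N^{-1}$.
\end{lem}

\pf By Lemma \ref{diag} the graph of $\iota$ is locally closed in $H\times M$. Its boundary contains no point $(h,\iota(h'))$, since $x_h$ and $x_{h'}$ are orthogonal for $h\ne h'$. As $H$ is proper, the image of this boundary in $M$ is closed. Removing it from $M$ makes the graph closed and $\iota$ proper. The map $\iota$ is injective on points, and its differential is the inclusion of the subbundle $\cT_H\subset\cH^1(\cA_H)$, with quotient $N$. So $\iota$ is a proper monomorphism, that is a closed immersion. Since $H$ is smooth, the conormal sheaf is the kernel of $\iota^*\Omega_M=\cH^1(\cA_H)^\vee\to\Omega_H$. \epf

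Consider the condition
\begin{equation}\tag{V}
H^0(H,\cT_H\otimes N^{-n})=H^0(H,\Lambda^2\cT_H\otimes N^{-n})=0\qquad\text{for all }n\geq1 .
\end{equation}
It is empty for $d=1$, and it holds if $N$ is a large power of an ample line bundle. It also holds if $N$ is ample and no component of $H$ is uniruled. Indeed $\Omega_H$, and hence $\Lambda^2\Omega_H$, is then nef on a general complete intersection curve of large degree \cite{mi}.

\begin{prop}\label{comm}
If \textup{(V)} holds, all the $x_h$ are point objects of dimension $d$.
\end{prop}

\pf Choose $M$ as in Lemma \ref{closed} and let $I$ be the ideal of $H$. We show by induction that the surjections $N^{-a}\to I^a/I^{a+1}$ are bijective. Suppose this is known for $a<n$, where $n\geq2$, and let $H_n\subset M$ be defined by $I^n$.

Let $V\to H$ be \'etale, with $V$ affine and $\beta$ and $N$ trivial on $V$, and let $V_n\to H_n$ be the corresponding \'etale map. As $V$ is smooth, there is an isomorphism $\OO_{V_n}\simeq\OO_V[t]/t^n$. The obstruction to extending the universal family to $\OO_V[t]/t^{n+1}$ is an element
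$$o_V\in\Gamma(V,\cH^2(\cA_H)\otimes N^{-n}),$$
where we identify the ideal $(t^n)$ with $(I/I^2)^{\otimes n}$. It does not depend on the chosen isomorphism. Indeed, for another choice with coordinate $t'$, the isomorphism $\OO_V[t']/t'^n\simeq\OO_V[t]/t^n$ lifts to order $n+1$ because $\OO_V[t']$ is smooth. The lift sends $t'$ to $ut$ and $t'^n$ to $u^nt^n$ for a unit $u$, so it respects our identifications. The $o_V$ therefore glue to a global section of $\cH^2(\cA_H)\otimes N^{-n}$.

This sheaf is an extension of $\cT_H\otimes N^{1-n}$ by $\Lambda^2\cT_H\otimes N^{-n}$, so the section is zero by (V). Hence $V_n\to M$ extends to $\mathrm{Spec}\,\OO_V[t]/t^{n+1}$. The resulting composite $N^{-n}\to I^n/I^{n+1}\to(t^n)$ is bijective over $V$, which completes the induction.

It follows that $M$ is smooth of dimension $d$ along $H$. The morphism of dg-algebras $\RHom_M(k(h),k(h))\to T(x_h,x_h)$ is bijective on $H^1$, so it is a quasi-isomorphism by Lemma \ref{ext}(2). Its source is quasi-isomorphic to an exterior algebra. \epf

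\begin{prop}\label{excision}
Suppose that all the $x_h$ are point objects. We can choose $M$ with the following properties.
\begin{enumerate}
\item $M$ is smooth of dimension $d$, each of its components meets $H$, and $H$ is a closed divisor in $M$ with normal bundle $N$.
\item The counit $\phi i_*=\phi\Phi\iota_*\to\iota_*$ is an equivalence.
\item There is an equivalence $\phi L\simeq\OO(H)\otimes\phi$ under which $\phi s$ is the canonical section of $\OO(H)$.
\end{enumerate}
\end{prop}

\pf (1) follows from Lemmas \ref{point} and \ref{closed}.

(2) For $h\in H$ and $P\in\Perf(H,\beta)$, consider the map
$$\Phi:\RHom_M(\iota_*P,k(h))\longrightarrow T(i_*P,x_h).$$
It is induced by a morphism $\iota^!k(h)\to i^!x_h$ of perfect complexes on $H$. It is a quasi-isomorphism when $P$ is a skyscraper, by Lemmas \ref{point} and \ref{ext}(1), hence for all $P$. This says that the cone of $\phi i_*P\to\iota_*P$ has zero fibre at every point of $H$. We take for $P$ a generator and remove the support of this cone from $M$.

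(3) By (2), $\phi$ carries the unit $\id\to i_*i^*$ to the unit $\phi\to\iota_*\iota^*\phi$. Taking fibres gives $\phi L^{-1}\simeq\OO(-H)\otimes\phi$ over $\phi$. \epf

These properties persist when $M$ is shrunk around $H$. By (2) and adjunction, $\phi$ is bijective on morphisms whose target is of the form $i_*P$, whether $P$ is an object or a dg-functor. By (3), $\phi L^n\simeq\OO(nH)\otimes\phi$. Adjunction for the object $L^{-n}E$ then shows that for $E\in T$ and $P\in D(M,\alpha)$ the composite
\begin{equation}\label{adj}
\Hom^j(E,L^n\Phi P)\xrightarrow{\ \phi\ }\Hom^j(\phi E,\phi\Phi P(nH))\longrightarrow\Hom^j(\phi E,P(nH))
\end{equation}
is bijective.

\section{The homogeneous coordinate ring}\label{ring}

In this section $N$ is ample, the $x_h$ are point objects, and $M$ is as in Proposition \ref{excision}. We put
$$Z=\bigoplus_{n\geq0}Z_n,\qquad Z_n=\Hom^0(\id,L^n).$$
This is a graded algebra under horizontal composition: for $z\in Z_n$ and $w\in Z_m$,
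$$zw=(zL^m)\circ w=(L^nw)\circ z .$$
By \eqref{scalar}, $\phi z$ is the multiplication by a section $\rho(z)$ of $\OO(nH)$. We get a morphism of graded algebras $\rho:Z\to\bigoplus_nH^0(M,\OO(nH))$.

\begin{prop}\label{Z}
The algebra $Z$ is commutative and finitely generated, $s$ is not a zero divisor, and $Ls=sL$. The map $Z_n/sZ_{n-1}\to H^0(H,N^n)$ induced by $\rho$ is injective for $n\geq1$ and bijective for $n\gg0$.
\end{prop}

\pf For $0\leq m<n$, the cone of $s^{n-m}:L^m\to L^n$ is an iterated extension of dg-functors $i_*i^*L^a$. So $\phi$ is bijective on morphisms with target this cone, and it carries the cone to $(\OO(nH)/\OO(mH))\otimes\phi$. With \eqref{scalar} we obtain an exact sequence
\begin{equation}\label{key}
0\to Z_m\xrightarrow{s^{n-m}}Z_n\xrightarrow{\ \rho\ }H^0(M,\OO(nH)/\OO(mH))\to\Hom^1(\id,L^m).
\end{equation}
For $m=n-1$ this shows that left multiplication by $s$ is injective and that $Z_n/sZ_{n-1}$ embeds in $H^0(H,N^n)$.

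As $L$ is invertible, the formula $Lw=\tau(w)L$ defines a linear automorphism $\tau$ of each $Z_m$, and $zw=\tau^n(w)z$ for $z\in Z_n$. In particular $sw=\tau(w)s$, so right multiplication by $s$ is injective too. Taking $w=s$ gives $\tau(s)=s$. Then $ws=\tau^m(s)w=sw=\tau(w)s$, so $\tau$ is the identity and $Z$ is commutative.

Put $Q_n=\OO(nH)/\OO$. For $n\gg0$ we have $H^1(H,N^n)=0$, so the maps $H^1(Q_{n-1})\to H^1(Q_n)$ are surjective. These spaces are finite dimensional, so the maps are eventually bijective. Hence $H^0(Q_n)/H^0(Q_{n-1})=H^0(H,N^n)$ for $n\gg0$. Now consider the maps
$$H^0(Q_{n-1})/\rho(Z_{n-1})\longrightarrow H^0(Q_n)/\rho(Z_n).$$
They are injective by \eqref{key} with $m=n-1$. By \eqref{key} with $m=0$, all these quotients embed in $\Hom^1(\id,\id)=HH^1(T)$, which is finite dimensional because $T$ is saturated. So the maps are bijective for $n\gg0$, and then $Z_n\to H^0(H,N^n)$ is surjective.

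Thus $Z/sZ\to\bigoplus_nH^0(H,N^n)$ has finite dimensional kernel and cokernel. It follows that $Z/sZ$, and hence $Z$, is finitely generated. \epf

Let $Y=\Proj Z$. By Proposition \ref{Z} the subscheme $\{s=0\}$ is $H$, and $Z_n$ has no base point on $Y$ or on $M$ for $n\gg0$. So $\OO_Y(1)$ is invertible, $H$ is an ample Cartier divisor in $Y$, and $Y$ is smooth of dimension $d$ along $H$. The morphism $\rho$ defines
$$\pi:M\longrightarrow Y,\qquad\pi^*\OO_Y(1)=\OO(H).$$
The scheme-theoretic preimage of $H$ is $H$, on which $\pi$ is the identity. Hence $\pi$ is \'etale along $H$, and we shrink $M$ so that it is \'etale.

For $E\in T$ and $F\in\widehat T$ we consider the graded $Z$-module
$$V^j(E,F)=\bigoplus_{m\geq0}\Hom^j(E,L^mF).$$
An element $z\in Z_n$ acts on $u:E\to L^mF[j]$ by $zu=z_{L^mF[j]}\circ u=L^n(u)\circ z_E$. Let $\cV^j(E,F)$ be the associated sheaf on $Y$. The dg-functor $\phi$ induces
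$$c:\pi^*\cV^j(E,F)\longrightarrow\sExt^j(\phi E,\phi F).$$
As $\pi$ is flat, this is a morphism of cohomological functors in each variable.

\begin{prop}\label{compare}
For $E,F\in T$ the $Z$-module $\bigoplus_jV^j(E,F)$ is finitely generated. After shrinking $M$ around $H$, the morphism $c$ is bijective for all $E\in T$ and $F\in\widehat T$.
\end{prop}

\pf Suppose first that $F=i_*P$, and put $Q=\sHom(i^*E,P)\in\Perf(H)$. By \eqref{adj} we have $V^j(E,F)=\bigoplus_mH^j(H,Q\otimes N^m)$. These modules are finitely generated and almost all zero, and the associated sheaves are the $\cH^j(Q)$. As $\phi F\simeq\iota_*P$, the morphism $c$ is bijective in this case.

For $F\in T$ we use the triangle $F\to LF\to i_*P$, with $P=i^*LF$. Since $Ls=sL$, its first arrow induces the multiplication by $s$ on $V^*(E,F)$. So the part of positive degree of $V^*(E,F)/s$ embeds in $V^*(E,i_*P)$. Finite generation follows from the graded Nakayama lemma.

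Let $h\in H$, and let $t$ be a local equation of $H$. Write $c:A^j\to B^j$ for the \'etale stalk of $c$ at $h$. It is a morphism of finitely generated modules over a noetherian local ring. By the first case, the triangle gives a commutative diagram with exact rows
$$\begin{array}{ccccccccc}
C^{j-1}&\xrightarrow{\partial}&A^j&\xrightarrow{\ t\ }&A^j&\to&C^j&\xrightarrow{\partial}&A^{j+1}\\
\|&&\downarrow&&\downarrow&&\|&&\downarrow\\
C^{j-1}&\to&B^j&\xrightarrow{\ t\ }&B^j&\to&C^j&\to&B^{j+1}.
\end{array}$$
Let $a\in A^j$ with $c(a)=0$. Its image in $C^j$ is zero, so $a=ta'$. As $tc(a')=0$, we can change $a'$ by an element of $\partial C^{j-1}$ so that $c(a')=0$. Hence $\ker c=t\ker c$, and $c$ is injective for all $j$ by Nakayama's lemma. Let now $b\in B^j$, with image $e\in C^j$. We have $c(\partial e)=0$, so $\partial e=0$, and $b\in c(A^j)+tB^j$. By Nakayama's lemma again, $c$ is surjective.

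We apply this to $E=F=G$, and remove from $M$ the supports of the kernels and cokernels of $c$, of which only finitely many are non-zero. By d\'evissage $c$ is then bijective for all $E,F\in T$. Both sides commute with direct sums in $F$, which gives the case $F\in\widehat T$. \epf

\section{The hyperplane theorem}

We can now prove the main result.

\begin{thm}\label{main}
Let $T$ be a saturated dg-category and $i^*:T\to\Perf(H,\beta)$ a divisor of dimension $d-1$ whose normal bundle $N$ is ample. Suppose that one of the following conditions holds.
\begin{itemize}
\item Condition \textup{(V)} is satisfied; for instance, no component of $H$ is uniruled.
\item All the objects $i_*k(h)$ are point objects.
\end{itemize}
Then there is a smooth open subscheme $U\subset M_T$, with universal family $\phi:T\to\Perf(U,\alpha)$, which has the following properties.
\begin{enumerate}
\item $U$ is the complement of a finite set in a normal projective scheme $X$ of pure dimension $d$. There is a closed immersion $\iota:H\to U$ which makes $H$ an ample divisor of $X$ with normal bundle $N$. If $H$ is connected, so is $X$.
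\item We have $\phi L\simeq\OO(H)\otimes\phi$ and $\iota^*\phi\simeq i^*$, the latter up to a shift on each component if $H$ is not connected.
\item The adjoint $\Phi:D(U,\alpha)\to\widehat T$ is fully faithful, and the kernel of $\phi$ on $\widehat T$ is generated by one object $K\in T$. If $\cK\subset T$ is the thick subcategory generated by $K$, then $\phi$ induces a Morita equivalence
$$T/\cK\simeq\Perf(U,\alpha).$$
\end{enumerate}
\end{thm}

\pf By Proposition \ref{comm} the $x_h$ are point objects in both cases, so $M_T$ is smooth along $H$. For $y\in M_T$, let $e(y)$ be the least $j$ with $\Hom^j(G,x_y)\neq0$. This function is constant on a dense open subset of each component of the smooth locus. We shift $i^*$ on each component of $H$ so that the corresponding generic value is $0$. This changes neither $L$ nor $s$, and if $H$ is connected we undo the shift at the end. We then choose $M$ as in Proposition \ref{compare}. There is a dense open subspace $M^0\subset M$ on which $e=0$.

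\medskip
\emph{Step 1: $\pi:M\to Y$ is an open immersion.} Let $y,y'\in M$ have the same image. By \eqref{adj} with $P=k(y)$, the sheaf $\cV^j(E,x_y)$ is the skyscraper at $\pi(y)$ with fibre $\Hom^j(E,x_y)$. Proposition \ref{compare} with $E=G$ shows that $\phi x_y$ has finite support. Let $P$ be its summand supported at $y'$. The same proposition gives isomorphisms
$$\Hom^j(E,x_y)\simeq\Hom^j(\phi E,P)=\Hom^j(E,\Phi P),$$
functorial in $E\in T$. Hence $x_y\simeq\Phi P$. Taking $E=x_y$ shows that $P$ is simple, so $P\simeq k(y')[n]$ and
$$x_y\simeq x_{y'}[n]\qquad\text{for some }n\in\mathbb Z .$$
If $y,y'\in M^0$ then $n=0$, so $y=y'$. Since $\pi$ is \'etale, $M^0\times_YM^0$ is dense in $M\times_YM$. So in general $(y,y')$ lies in the closure of the diagonal. By Lemma \ref{diag}, both $\Hom^n(x_y,x_y)$ and $\Hom^{-n}(x_y,x_y)$ are non-zero. As $x_y$ is simple, $n=0$ and $y=y'$. An \'etale morphism which is injective on $k$-points is an open immersion.

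We put $U=M\subset Y$. The closed set $Y\setminus U$ does not meet the ample divisor $H$, so it is finite. Let $X$ be the normalization of the reduced closure of $U$ in $Y$. Then (1) and (2) hold.

\medskip
\emph{Step 2: $\Phi$ is fully faithful.} Let $P\in D(U,\alpha)$, and let $f\in Z$ be homogeneous of positive degree with $Y_f:=\{f\neq0\}\subset U$. We take $E=G$ in \eqref{adj}, sum over $n$, invert $f$ and take the part of degree zero. We find that the composite
$$\Gamma(Y_f,\cV^j(G,\Phi P))\xrightarrow{\ c\ }\Gamma(Y_f,\sExt^j(\phi G,\phi\Phi P))\longrightarrow\Gamma(Y_f,\sExt^j(\phi G,P))$$
is bijective. The first map is bijective by Proposition \ref{compare}, so the second one is too. The affine schemes $Y_f$ cover $U$ and $\phi G$ has full support. Hence the counit $\phi\Phi P\to P$ is an equivalence.

\medskip
\emph{Step 3: the kernel.} Choose homogeneous elements $f_1,\dots,f_r\in Z$, of positive degrees $n_1,\dots,n_r$, whose common zero set is $Y\setminus U$. Put $K_0=G$, let $K_a$ be the cone of $f_a:K_{a-1}\to L^{n_a}K_{a-1}$, and put $K=K_r$. The support of $\phi K$ lies in all the sets $\{f_a=0\}$, so $\phi K=0$. In particular $i^*K=0$ and $LK\simeq K$.

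To see that $K$ generates the kernel, we must show that an object $F\in\widehat T$ with $\phi F=0$ and $\Hom^*(K,F)=0$ is zero. We prove that $V^*(K_a,F)=0$ by descending induction on $a$. For $a=r$ this follows from $LK\simeq K$. Suppose it holds for $a$, and let $u\in V^*(K_{a-1},F)$ be homogeneous of degree $m$. If $f_au=0$, then $L^{n_a}(u)$ factors through $K_a$, so $u=0$. Thus $f_a$ acts injectively. On the other hand $\cV^*(K_{a-1},L^mF)$ vanishes on $Y_{f_a}\subset U$ by Proposition \ref{compare}, so a power of $f_a$ kills $u$. Hence $V^*(K_{a-1},F)=0$. For $a=0$ we get $\Hom^*(G,F)=0$, so $F=0$.

By Steps 2 and 3, $D(U,\alpha)$ is the quotient of $\widehat T$ by the localizing subcategory generated by the compact object $K$. The last assertion of (3) follows from the localization theorem of \cite{ne}. \epf

The same theorem of \cite{ne} shows that $\cK$ is the kernel of $\phi$ on $T$. By Proposition \ref{compare}, it consists of the objects $E$ such that $\cV^*(G,E)$ is supported on the finite set $Y\setminus U$.

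\begin{cor}\label{dichotomy}
In the situation of Theorem \ref{main}, a simple object $E$ with $i^*E=0$ either lies in $\cK$ or is a shift of $x_y$ for some $y\in U$.
\end{cor}

\pf We first show that $T(x_y,F)=0$ for $y\in U$ and $F\in\cK$. Choose $f\in Z_n$ with $y\in Y_f\subset U$. The morphism $f:x_y\to L^nx_y$ is an equivalence, because both objects lie in the image of $\Phi$ and $\rho(f)$ does not vanish at $y$. So $f$ acts injectively on $V^*(x_y,F)$. As in Step 3 it also acts locally nilpotently, and this module is zero.

The closure in $X$ of the support of $\phi E$ does not meet $H$, so this support is finite. Hence $\Phi\phi E$ is a finite extension of shifts of objects $x_y$. The fibre of $E\to\Phi\phi E$ lies in $\cK$, and the triangle splits by the first paragraph. As $E$ is indecomposable, either $E\in\cK$, or $E\simeq\Phi\phi E$ with $\phi E$ simple and of finite support. \epf

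\section{Reconstruction without a t-structure}

\begin{df}
Let $\cP$ be a system of points of dimension $d\geq1$ in $T$. An \emph{ample divisor of $\cP$} is a divisor $i^*:T\to\Perf(H,\beta)$ satisfying the following conditions.
\begin{enumerate}
\item Every $i_*k(h)$ is a shift of an element of $\cP$.
\item The normal bundle is ample.
\item If $i^*E=0$, then $T(E,x)=0$ for all but finitely many $x\in\cP$.
\end{enumerate}
\end{df}

The last condition says that every object with infinite support meets $H$.

\begin{thm}\label{recon}
Let $\cP$ be a system of points of dimension $d\geq1$ in a saturated dg-category $T$. The following assertions are equivalent.
\begin{enumerate}
\item $\cP$ has an ample divisor.
\item There are a smooth projective scheme $X$, a class $\alpha\in H^2_{et}(X,\mathbb G_m)$ and a quasi-equivalence $T\simeq\Perf(X,\alpha)$ which identifies the elements of $\cP$, up to shifts, with the skyscraper sheaves.
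\end{enumerate}
\end{thm}

\pf If (2) holds, we take a smooth hyperplane section of $X$. Suppose that (1) holds, and apply Theorem \ref{main}.

An element of $\cP$ is either a shift of some $x_h$ or killed by $i^*$. By Corollary \ref{dichotomy} it is a shift of some $x_y$ with $y\in U$, or it lies in $\cK$. Since $K$ generates $\cK$ and $i^*K=0$, only finitely many elements $q_1,\dots,q_r$ of $\cP$ lie in $\cK$. Since no non-zero object is orthogonal to $\cP$, every $x_y$ is a shift of an element of $\cP$, and no non-zero object of $\cK$ is orthogonal to all the $q_a$. Here left and right orthogonality to a point object agree, by Serre duality.

We view $q_1$ as a point of $M_T$, and let $W$ be a smooth irreducible open neighbourhood of it, of finite type, with universal family $\phi_W$. By Lemma \ref{point}, the counit $\phi_W(q_1)\to k(q_1)$ is an equivalence near $q_1$. The complexes $\phi_W(q_a)$ for $a\neq1$ vanish near $q_1$. So does $\phi_W(i_*P)$ for a generator $P$, because $i^!q_1=0$. After shrinking $W$, every $x_w$ with $w\in W\setminus\{q_1\}$ is therefore orthogonal to all the $q_a$ and killed by $i^!$, hence by $i^*$. By Corollary \ref{dichotomy} it is a shift of a point of $U$. The shifts $U[n]$ are pairwise disjoint open subspaces of $M_T$, and $W\setminus\{q_1\}$ is irreducible, so it lies in one of them. We shift $q_1$ so that it lies in $U$, and do the same for the other $q_a$.

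Then $M'=U\cup\{q_1,\dots,q_r\}$ is a smooth open subspace of finite type of $M_T$. Its points are pairwise orthogonal, so it is separated by Lemma \ref{diag}. Let $\phi'$ be its universal family, $\Phi'$ the adjoint, and $j:U\to M'$ the inclusion, so that $\Phi=\Phi'j_*$.

The counit of $(\phi',\Phi')$ is an equivalence on each $k(q_a)$, by Lemma \ref{point} and orthogonality. On $j_*P$, for $P\in D(U,\alpha)$, it is an equivalence over $U$. The fibre of $j_*P$ at $q_a$ is zero. The fibre of $\phi'\Phi P$ at $q_a$ is also zero, since its dual is
$$\widehat T(\Phi P,q_a)\simeq\widehat T(q_a[-d],\Phi P)^\vee\simeq\RHom(\phi q_a[-d],P)^\vee=0 .$$
So the counit is an equivalence on $j_*P$. These objects and the $k(q_a)$ generate $D(M',\alpha)$, hence $\Phi'$ is fully faithful.

For $E\in\cK$ the complex $\phi'E$ has finite support, so the cone of $E\to\Phi'\phi'E$ lies in $T$. It is killed by $\phi'$, hence orthogonal to $\cP$, hence zero. The image of $\Phi'$ is thus a localizing subcategory containing $\cK$ and the image of $\Phi$. By Theorem \ref{main}(3) it is all of $\widehat T$. Therefore $T\simeq\Perf(M',\alpha)$.

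A separated algebraic space of finite type with a proper dg-category of twisted perfect complexes is proper \cite[Lem. 7.3]{tv2}. So $M'$ is proper. It has the properties of Proposition \ref{excision}, so \S\ref{ring} provides a morphism $M'\to Y$ extending the inclusion of $U$. This morphism is proper and quasi-finite, hence finite, and $M'$ is projective. \epf

In dimension one, divisors are always available.

\begin{cor}\label{curves}
Let $T$ be a saturated dg-category.
\begin{enumerate}
\item If $x\in T$ is a $1$-spherical object, there are a smooth curve $U$, a thick subcategory $\cK$ generated by one object, and a Morita equivalence $T/\cK\simeq\Perf(U)$ which sends $x$ to a skyscraper sheaf.
\item If $T$ has a bounded system of points of dimension $1$, then $T\simeq\Perf(X)$ for a smooth projective curve $X$, possibly not connected.
\end{enumerate}
\end{cor}

\pf Gerbes on curves are trivial by Tsen's theorem. Assertion (1) is Theorem \ref{main} for $H$ a point. For (2), let $W\subset M_T$ be an open subspace of finite type containing the system $\cP$. By Lemma \ref{point}, the finitely many irreducible components of $W$ which meet $\cP$ are curves. Choose an element of $\cP$ on each of them. This defines a divisor. If $i^*E=0$, the support of $\phi_W(E)$ is closed and contains none of these curves, so it meets $\cP$ in a finite set. The divisor is thus ample, and Theorem \ref{recon} applies. \epf

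\section{Calabi--Yau and Fano categories}

\begin{lem}\label{canonical}
In the situation of Theorem \ref{main}, if $S_T\simeq L^m[d]$ then $K_X\sim mH$.
\end{lem}

\pf As $\phi\Phi\simeq\id$, formula \eqref{local} gives $\cH^p(\cA_U)=\Lambda^p\cT_U$. The functor $S_T$ acts on the universal object over $U$ as the tensor product by $\OO(mH)[d]$. So Serre duality gives $\cA_U^\vee\simeq\cA_U(mH)[d]$, and taking $\cH^{-d}$ we find $\omega_U\simeq\OO(mH)$. If $d\geq2$, the complement of $U$ has codimension at least two. If $d=1$, the conclusion is to be read on $U$; we will not use this case. \epf

In the next statement nothing is assumed about the twist of the spherical functor.

\begin{thm}\label{cy}
Let $T$ be a saturated dg-category with $S_T\simeq[d]$, where $d\geq2$. Let $H$ be a smooth connected projective variety of dimension $d-1$ with ample canonical bundle. Then every non-zero spherical dg-functor $i^*:T\to\Perf(H)$ is a divisor with normal bundle $\omega_H$. The conclusions of Theorem \ref{main} hold, and $K_X\sim0$.
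\end{thm}

\pf By \cite[Thm. 3.1]{bo}, the autoequivalence $C$ has the form $\sigma_*(\mathcal L\otimes-)[n]$, with $\sigma$ an automorphism and $\mathcal L$ a line bundle. We have $i^!\simeq S_Hi^*S_T^{-1}\simeq\omega_H\otimes i^*[-1]$. Comparing with \eqref{shriek}, the autoequivalence $\Psi=C(\omega_H\otimes-)[-2]$ satisfies $\Psi i^*\simeq i^*$. It fixes a non-zero bounded complex, so $n=2$.

As in Lemma \ref{ext}, it follows that $\Hom^j(x_h,x_{h'})=\Hom^j(k(h),k(h'))$ for $j\leq0$. So the $x_h$ are simple and pairwise non-isomorphic. Passing to right adjoints we have $i_*\Psi^{-1}\simeq i_*$, so $x_{\sigma(h)}\simeq x_h$ and $\sigma$ is the identity. By \eqref{scalar}, the equivalence $i^*\simeq\Psi i^*$ is a nowhere vanishing section of $\mathcal L\otimes\omega_H$. Thus $C\simeq\omega_H^{-1}[2]$. As $H$ is not uniruled, Theorem \ref{main} and Lemma \ref{canonical} apply. \epf

We call a divisor \emph{anticanonical} if $H$ is connected, $\omega_H$ is trivial and $S_T\simeq L^{-1}[d]$. We call it \emph{split} if the morphism $\theta$ of \eqref{triangles} is zero, that is if the counit $i^*i_*\to\id$ has a section.

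\begin{thm}\label{fano}
Let $T$ be a saturated dg-category with an anticanonical divisor whose normal bundle is ample, where $d\geq2$. Then the conclusions of Theorem \ref{main} hold, and $-K_X\sim H$. If the divisor is not split, $X$ is a Fano variety with isolated Gorenstein canonical singularities.
\end{thm}

\pf The first assertion follows from Theorem \ref{main} and Lemma \ref{canonical}. Suppose that $X$ is not canonical. We show that it is a cone (compare \cite{is} for threefolds), and then that the divisor is split.

Let $\widetilde X\to X$ be a projective resolution which is an isomorphism over $U$. The divisor $K_{\widetilde X}+H$ is equivalent to an exceptional divisor with a negative coefficient, so it has no section. Hence $H^0(H,\omega_H)\to H^1(\widetilde X,\omega_{\widetilde X})$ is injective. By Serre duality and Hodge symmetry, $H^0(\widetilde X,\Omega^{d-1})\to H^0(H,\omega_H)$ is surjective. Since $\Omega_U^{d-1}\simeq\cT_U(-H)$, there is a vector field $v\in H^0(U,\cT_U(-H))$ whose image in $H^0(H,N\otimes N^{-1})$ is $1$.

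The field $v$ is a derivation of the ring $R=\Gamma(U\setminus H,\OO)=\Gamma(X\setminus H,\OO)$. It preserves $R_n=H^0(X,\OO(nH))$ and acts on $R_n/R_{n-1}$ by $-n$. Its eigenspaces identify the filtered ring $R$ with its associated graded ring. The latter is a subring of $\bigoplus_nH^0(H,N^n)$ of finite codimension, and the two are equal because $R$ is normal. So $X$ is the projective cone over $(H,N)$.

The vertex is not in $U$, so $U$ is the complement of a finite set in the total space of $N$. Let $r:U\to H$ be the projection. By purity and homotopy invariance of the Brauer group we have $\alpha\simeq r^*\beta$. Twisting by a line bundle from $H$, we may assume that this extends the given identification on $H$. Then $\iota^*r^*\simeq\id$, and the unit $\iota^*r^*\to\iota^*\iota_*\iota^*r^*$ is a section of the counit $\iota^*\iota_*\to\id$. By Proposition \ref{excision}(2) this counit is that of $(i^*,i_*)$, so the divisor is split. \epf

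Let $H$ be a smooth connected projective variety of dimension $d-1\geq1$ with trivial canonical bundle, and let $E_1,\dots,E_m$ be spherical objects on $H$, with twists $t_1,\dots,t_m$. Their directed category $T$ has a full exceptional collection, so it is saturated, and it comes with a dg-functor $i^*:T\to\Perf(H)$. By \cite[Thm. 3.0.1 and \S4.1]{ba}, $i^*$ is spherical, $C\simeq t_1\cdots t_m$, and the fibre of $\id\to i_*i^*$ is a shift of $S_T$. In particular we have a morphism $\theta:\id\to t_1\cdots t_m$.

\begin{cor}\label{twists}
Suppose that $t_1\cdots t_m$ is the tensor product by $N^{-1}[2]$ with $N$ ample, and that $\theta\neq0$. Then $H$ is an anticanonical divisor, with normal bundle $N$, in a Fano variety $X$ with isolated Gorenstein canonical singularities. The directed category localizes onto a twisted derived category of the complement of a finite subset of $X$. The degree $N^{d-1}$ is bounded in terms of $d$ only, and $N^2\leq72$ if $H$ is a surface.
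\end{cor}

\pf Theorem \ref{main} applies. Since $S_Tx_h\simeq x_h[d]$ and $Lx_h\simeq x_h$, the shift relating $S_T$ and $L^{-1}$ is $d$, and the divisor is anticanonical. We conclude by Theorem \ref{fano}. As $N^{d-1}=(-K_X)^d$, the bounds are those of \cite{bi} and \cite{pr}. \epf

\section{Two examples}\label{examples}

\noindent\textbf{Two planes.} Let $A$ be the graded algebra generated by $x$, $y$ and a central element $z$, with $xy-yx=z^2$. Let $T$ be the bounded derived category of finitely generated graded modules modulo finite dimensional ones. It is saturated, and reduction modulo $z$ is a divisor with $(H,N)=(\mathbb P^1,\OO(1))$. The cohomology of an object killed by $i^*$ consists of finite dimensional modules over the Weyl algebra, so such an object is zero. The conclusion of Theorem \ref{main} fails, and so does (V).

Let now $T$ be the category of perfect complexes on the weighted projective stack $\mathbb P(1,1,2)$, and $H$ a general curve of degree $4$. This is an anticanonical divisor. The surface $X$ is the quadric cone, and $\cK$ contains the skyscrapers at the orbifold point. So the finite set in Theorem \ref{main} cannot be omitted.

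\medskip
\noindent\textbf{A system of points which is not geometric.} We blow up an abelian surface twice, using two different Fourier--Mukai models. Let $B$ be an elliptic curve, $A=B\times B$, and $p:A\to B$ the second projection. Choose $b_1\neq b_2$ in $B$. Let $v_1$ be the skyscraper at a point over $b_1$, and $v_2$ the structure sheaf of $p^{-1}(b_2)$. Let $T$ be the triangulated dg-category generated by $\Perf(A)$ and two orthogonal exceptional objects $e_1,e_2$, with
$$T(e_a,F)=\RHom(v_a,F),\qquad T(F,e_a)=0\qquad\text{for }F\in\Perf(A).$$
It is a gluing of saturated dg-categories along a perfect bimodule, so it is saturated \cite{or2}.

\begin{prop}\label{counter}
The dg-category $T$ has a bounded system of points of dimension $2$. It is not equivalent to $\Perf(Y,\alpha)$ for any smooth proper algebraic space $Y$ and any class $\alpha$.
\end{prop}

\pf Let $T_a=\langle e_a,\Perf(A)\rangle\subset T$. The Fourier transform along the fibres of $p$ takes a skyscraper over $b_2$ to $v_2$. So by the blow-up formula of \cite{or1} we have $T_a\simeq\Perf(A_a)$, where $A_a$ is the blow-up of $A$ at a point over $b_a$. These equivalences respect the supports in $B$ of the objects of $\Perf(A)$. Let $\cP$ consist of the skyscrapers of $A_1$ which are not over $b_2$, and of the skyscrapers of $A_2$ which are over $b_2$. This set is bounded.

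A point $x$ of the first kind is built from $e_1$ and a complex on $A$ supported away from $b_2$. A point of the second kind is built from $e_2$ and a complex supported over $b_2$. So points of different kinds are orthogonal. We also have $T(S_T^{-1}x,e_2)=T(e_2,x)^\vee=0$, so $S_T^{-1}x$ lies in $T_1$ and equals $S_{T_1}^{-1}x=x[-2]$. The same argument applies to the second kind.

Let $F\in T$ be orthogonal to $\cP$, and let $F_1$, $F_2$ and $F_0$ be its images under the right adjoints to the inclusions of $T_1$, $T_2$ and $\Perf(A)$. Then $F_1$ is supported over $b_2$ and $F_2$ is supported away from $b_2$. Their common projection $F_0$ has both properties, so it is zero. Hence $F_a$ is a sum of shifts of $e_a$, which lies over $b_a$. This forces $F_1=F_2=0$, so $F=0$. Thus $\cP$ is a system of points.

Consider the alternating form $\chi_-(F,F')=\chi(F,F')-\chi(F',F)$. It vanishes on $\Perf(A)$, and $\chi_-(e_a,F)=\chi(v_a,F)$ for $F\in\Perf(A)$. Up to sign these two linear forms are the rank and the degree on the fibres, which are independent. So $\chi_-$ has rank $4$.

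Suppose that $T\simeq\Perf(Y,\alpha)$. As $T$ is indecomposable and has a non-zero object with $S_Tx\simeq x[2]$, the space $Y$ is a connected surface, hence projective. Choose a non-zero $\alpha$-twisted vector bundle $W$ and put $\delta(F)=K_Y\cdot c_1(W^\vee\otimes F)/\mathrm{rk}\,W$. The Riemann--Roch formula gives $\chi_-(F,F')=\delta(F)\,\mathrm{rk}\,F'-\delta(F')\,\mathrm{rk}\,F$. This form has rank at most $2$, a contradiction. \epf

\begin{thebibliography}{Ar-Ta-VdB}

\bibitem[An-Lo]{al} Anno, R.; Logvinenko, T. \emph{Spherical DG-functors.} J. Eur. Math. Soc. \textbf{19} (2017), 2577--2656.

\bibitem[Ar-Ta-VdB]{atv} Artin, M.; Tate, J.; Van den Bergh, M. \emph{Some algebras associated to automorphisms of elliptic curves.} The Grothendieck Festschrift, Vol. I, 33--85, Birkh\"auser, 1990.

\bibitem[Ba]{ba} Barbacovi, F. \emph{On the composition of two spherical twists.} arXiv:2006.06016.

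\bibitem[Be-Iy-Kr]{bik} Benson, D.; Iyengar, S.; Krause, H. \emph{Local cohomology and support for triangulated categories.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem[Bi]{bi} Birkar, C. \emph{Singularities of linear systems and boundedness of Fano varieties.} Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[Bo-Or]{bo} Bondal, A.; Orlov, D. \emph{Reconstruction of a variety from the derived category and groups of autoequivalences.} Compositio Math. \textbf{125} (2001), 327--344.

\bibitem[Ha]{ha} Hartshorne, R. \emph{Ample subvarieties of algebraic varieties.} Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Hu]{hu} Huybrechts, D. \emph{Fourier--Mukai transforms in algebraic geometry.} Oxford University Press, 2006.

\bibitem[Is]{is} Ishii, S. \emph{Quasi-Gorenstein Fano 3-folds with isolated non-rational loci.} Compositio Math. \textbf{77} (1991), 335--341.

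\bibitem[Mi]{mi} Miyaoka, Y. \emph{Deformations of a morphism along a foliation and applications.} Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 245--268.

\bibitem[Ne]{ne} Neeman, A. \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel.} Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 547--566.

\bibitem[No-VdB]{nv} Nordskova, A.; Van den Bergh, M. \emph{Groups generated by spherical twists on K3 surfaces and full exceptional collections on Fano threefolds.} arXiv:2412.06023.

\bibitem[Or1]{or1} Orlov, D. \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves.} Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 133--141.

\bibitem[Or2]{or2} Orlov, D. \emph{Smooth and proper noncommutative schemes and gluing of DG categories.} Adv. Math. \textbf{302} (2016), 59--105.

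\bibitem[Po]{po} Polishchuk, A. \emph{$A_\infty$-structures associated with pairs of $1$-spherical objects and noncommutative orders over curves.} arXiv:1805.11727.

\bibitem[Pr]{pr} Prokhorov, Yu. \emph{On the degree of Fano threefolds with canonical Gorenstein singularities.} Sb. Math. \textbf{196} (2005), 77--114.

\bibitem[Ro]{vr} van Roosmalen, A.-C. \emph{Abelian 1-Calabi--Yau categories.} Int. Math. Res. Not. (2008).

\bibitem[Se]{se} Seidel, P. \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. II.} arXiv:1404.1352.

\bibitem[Se-Th]{st} Seidel, P.; Thomas, R. \emph{Braid group actions on derived categories of coherent sheaves.} Duke Math. J. \textbf{108} (2001), 37--108.

\bibitem[To1]{to1} To\"en, B. \emph{The homotopy theory of dg-categories and derived Morita theory.} Invent. Math. \textbf{167} (2007), 615--667.

\bibitem[To2]{to2} To\"en, B. \emph{Derived Azumaya algebras and generators for twisted derived categories.} Invent. Math. \textbf{189} (2012), 581--652.

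\bibitem[To-Va1]{tv1} To\"en, B.; Vaqui\'e, M. \emph{Moduli of objects in dg-categories.} Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 387--444.

\bibitem[To-Va2]{tv2} To\"en, B.; Vaqui\'e, M. \emph{Syst\`emes de points dans les dg-cat\'egories satur\'ees.} arXiv:1504.07748.

\end{thebibliography}

\end{document}
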